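# Universal optimality of stripes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, equally spaced parallel stripes minimize the Gaussian interaction energy at every scale among all two-phase configurations with the same density of interface. Stripes are therefore universally optimal in the sense of Cohn and Kumar. When the Euclidean perimeter competes with any completely monotone repulsion, of any strength, the ground states are either uniform or striped. We apply this to the surface-charge model of Bellova, Julia and Otto. The proof uses a time-dependent entropy, built from a Jacobi theta function, that is convex along the heat flow and affine on stripes.

## 1. Introduction

Bellova, Julia and Otto [BJO] study charges $u=\pm1$ on a hyperplane, with an interfacial energy competing against the electrostatic energy. Following [ACO], they show that minimizers distribute their energy uniformly. The question behind both papers is whether such an isotropic competition produces a periodic pattern, which [BJO] regarded as out of reach. We answer it for all completely monotone interactions and in all dimensions.

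### 1.1. Results

Let $\mathbb T$ be a flat torus of any shape and any dimension $n\ge1$. We identify functions on $\mathbb T$ with periodic functions on $\mathbb R^n$. We write $\langle\cdot\rangle$ for the average over the whole space and $\langle\cdot\rangle_B$ for the average over a set $B$.

A *configuration* is a function $u\in BV(\mathbb T;\{\pm1\})$. Its mean is not prescribed. Its *interface density* and its *Gaussian energy* are
$$p(u)=\frac{|Du|(\mathbb T)}{|\mathbb T|},\qquad G_u(t)=\langle u\,e^{t\Delta}u\rangle .$$
A *stripe pattern of density* $p>0$ is a function $\operatorname{sgn}\cos(\frac{\pi p}{2}e\cdot x+\varphi)$ with $|e|=1$. Its stripes have width $2/p$, and its Gaussian energy is
$$\Theta(t,p)=\frac8{\pi^2}\sum_{j\ \mathrm{odd}}\frac1{j^2}\,e^{-t(\pi jp/2)^2}.$$
Sums over odd $j$ always run over $j=1,3,5,\dots$.

**Theorem 1 (universal optimality).** *Every configuration on a flat torus satisfies*
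$$G_u(t)\ge\Theta(t,p(u))\qquad\text{for all }t>0. \tag{1}$$
*If equality holds for one $t$, then $u$ is constant or a stripe pattern. Inequality (1) also holds on every closed connected Riemannian manifold with $\mathrm{Ric}\ge0$.*

This is the analogue for interfaces of universal optimality for point configurations [CK, CKMRV].

Call a multiplier $W$ *admissible* if
$$W(\lambda)=c+\int_{(0,\infty)}\big(e^{-t\lambda}-\mathbf 1_{\{t\le1\}}\big)\,d\nu(t),$$
where $c\in\mathbb R$ and $\nu\neq0$ is a positive measure with $\int\sqrt t\,e^{-\varepsilon t}d\nu<\infty$ for all $\varepsilon>0$. With $\hat u_k=\langle ue^{-ik\cdot x}\rangle$, put
$$N_W(u)=\sum_kW(|k|^2)|\hat u_k|^2,\qquad N_W^*(p)=\frac8{\pi^2}\sum_{j\ \mathrm{odd}}\frac{W((\pi jp/2)^2)}{j^2}.$$
If $W(0)=\infty$, then $N_W(u)$ is finite only when $\langle u\rangle=0$. The admissible class contains:

- Every nonconstant completely monotone $W$. Examples are $\lambda^{-a}$ for $a>0$, the Yukawa multipliers $(\lambda+a)^{-1}$, and the multiplier $(1-e^{-a\sqrt\lambda})/\sqrt\lambda$ of a perpendicularly magnetized film.
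- The multiplier of every nonzero decaying kernel $K(x)$ that is completely monotone in $|x|^2$ and satisfies $\int_{|x|<1}|x|K<\infty$, after subtracting the constant self-energy. Examples are $|x|^{-a}$ for $0<a<n+1$ and $(1+|x|^2)^{-a}$ for all $a>0$.

To measure local closeness to stripes, let
$$\delta_{q,r}(u,x)=\min\big\{\langle|u-S|\rangle_{B_r(x)}:\ S\text{ a stripe pattern of density }q\big\}.$$

**Theorem 2 (ground states).** *Let $W$ be admissible, and set $\gamma_c=\frac2{\sqrt\pi}\int\sqrt t\,d\nu\in(0,\infty]$. For $\gamma>0$ let $\mathcal E(u)=\gamma p(u)+N_W(u)$.*

*(a) Every nonconstant configuration satisfies $N_W(u)\ge N_W^*(p(u))$. Equality holds only for stripe patterns.*

*(b) If $\gamma\ge\gamma_c$, the minimizers of $\mathcal E$ are the constants. If $\gamma<\gamma_c$, the function $\gamma p+N_W^*(p)$ has a unique minimizer $q>0$. Call its minimum $e_*$. Then $\mathcal E(u)\ge e_*$ on every flat torus, with equality exactly for stripe patterns of density $q$.*

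*(c) Let $\gamma<\gamma_c$, and let $u_i$ be configurations on arbitrary $n$-dimensional flat tori with $\mathcal E(u_i)\to e_*$. Then $\langle\delta_{q,r}(u_i,\cdot)\rangle\to0$ for every $r>0$. This applies to minimizers on cubic tori whose side tends to infinity.*

We now recall the model of [BJO]. Let $d=n+1$ and $Q_L=(-L/2,L/2)^n\times(0,L)$, with bottom face $\underline Q_L$. The energy is
$$E(u,b,Q_L)=\int_{\underline Q_L}|Du|+\frac12\int_{Q_L}|b|^2,\qquad \operatorname{div}b=0\ \text{ in }Q_L,\qquad b\cdot e_d=u\in\{\pm1\}\ \text{ on }\underline Q_L .$$
Let $\sigma(Q_L)$ and $\sigma^0(Q_L)$ be the minimum of $E/L^n$ with free and with zero-flux conditions on the other faces. Let $\sigma^{\rm per}(Q_L)$ be the minimum with periodic lateral conditions and a free top. By [BJO, Theorem 1], all three converge at rate $L^{-1/2}$ to a constant $\sigma^*$, and periodic minimizers satisfy
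$$|l^{-n}E(u,b,Q_l)-\sigma^*|\le Cl^{-1/2}\qquad(L\ge l\gg1). \tag{2}$$

**Theorem 3 (surface charges).** *Let $d\ge2$, $q_*=\sqrt{7\zeta(3)/\pi^3}$ and $h_*=2/q_*\approx3.839$.*

*(a) We have $\sigma^*=2q_*\approx1.0419$. For large $L$,*
$$|\sigma^{\rm per}(Q_L)-\sigma^*|+|\sigma^0(Q_L)-\sigma^*|\le CL^{-2},\qquad|\sigma(Q_L)-\sigma^*|\le CL^{-1}.$$

*(b) For each large integer $m$ there is a length $L_m=2mh_*+o(1)$ for which the periodic minimizers are exactly the $L_m$-periodic stripe patterns of width $L_m/(2m)$.*

*(c) For all $r,\varepsilon>0$ there is $l_0$ with the following property. If $L\ge l\ge l_0$, then every periodic minimizer satisfies $\langle\delta_{q_*,r}(u,\cdot)\rangle_{\underline Q}\le\varepsilon$ on every cube $\underline Q\subset\mathbb R^n$ of side $l$.*

Theorem 1 also gives the optimal constant in Buser's inequality.

**Corollary 4.** *On a closed connected manifold with $\mathrm{Ric}\ge0$, the first nonzero eigenvalue and the Cheeger constant satisfy $\lambda_1\le\frac{\pi^2}4h^2$. Circles give equality.*

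### 1.2. Earlier work and what is new

Periodicity in one dimension is classical; see for example [Mü]. For $n=1$, inequality (1) belongs to the extremal theory of variation-diminishing kernels [Pi]. In higher dimensions, stripes were obtained for lattice and anisotropic models [GS, GR, DR1] and in thin domains [MS]. Daneri and Runa [DR2] treated isotropic power laws that decay at least like $|x|^{-n-3}$, for $\gamma$ close to $\gamma_c$.

The strongest previous result is due to Reggiani [Reg]. He proved the sharp lower bound of Theorem 2(b), with its equality cases, for $W=(\lambda+a)^{-1}$ with $a\ge0$, in dimensions $2\le n\le7$. He uses Fourier certificates, and explains why his argument does not directly extend to $n\ge8$.

Reggiani's inequalities can be superposed over $a$. For $n\le7$ they therefore also cover mixtures of Yukawa multipliers, including $\lambda^{-1/2}$ and the film multiplier. In particular, Theorem 3(a) and (b) can also be deduced from [Reg] when $d\le8$. For any such mixture, however, $\lambda^2|W'(\lambda)|$ is nondecreasing. This excludes Gaussians, all kernels $(1+|x|^2)^{-a}$, and $\lambda^{-a}$ for $a>1$.

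For the Gaussian energy itself, the known bound is $G_u(t)\ge1-2\sqrt{t/\pi}\,p(u)$; see [Le, DM]. This is the tangent line to (1) at $p=0$. It yields $\lambda_1<\pi h^2$ [DM].

To our knowledge, Theorem 1 is new in every dimension $n\ge2$. It contains Reggiani's inequalities, removes the restriction $n\le7$, and reaches the whole completely monotone class. Our proof is independent of [Reg]. We do not determine the minimizers for prescribed unequal volume fractions, or the exact minimizers on tori that the optimal stripes do not fit.

### 1.3. Idea of the proof

Let $w=e^{t\Delta}u$, and let $f_t$ be the heat flow of a square wave. Fix $T>0$. We build a function $\Phi(t,w)$ with $\Phi(T,w)=w^2/2$, such that $\Phi_w(t,\cdot)$ maps $f_t$ to $f_{2T-t}$.

The entropy $\langle\Phi(t,w)\rangle$ is affine in $t$ for stripes, and we show that it is convex for every $u$. Its initial value does not depend on $u$. Its initial slope is controlled by $p(u)$. Its final value is $G_u(2T)/2$. Inequality (1) is then the statement that a convex function lies above its tangent.

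The convexity is modelled on the Bakry–Émery calculus for entropies with concave $1/\Phi''$; see [BGL]. The time dependence of $\Phi$ requires a further estimate for the curvature of level sets. This is provided in Section 3 by a variant of Reilly's formula [Rei].

Throughout, $M$ is a closed connected manifold with $\mathrm{Ric}\ge0$, for example a flat torus.

## 2. The entropy

### 2.1. The heat flow of the square wave

The heat flow of $\operatorname{sgn}\cos x$, which has density $2/\pi$, is
$$f_t(x)=\frac4\pi\sum_{m\ge0}\frac{(-1)^m}{2m+1}e^{-(2m+1)^2t}\cos((2m+1)x).$$
Expressing the cosines through Chebyshev polynomials gives $f_t(x)=F_t(\cos x)$ for all complex $x$. Here $F_t(\xi)$ is odd and entire in $\xi$, is smooth in $(t,\xi)$ for $t>0$, and satisfies
$$\partial_tF_t=\mathcal LF_t,\qquad\mathcal L=(1-\xi^2)\partial_\xi^2-\xi\partial_\xi .$$

We have $-\partial_xf_t=\frac2\pi\vartheta_1(x,\mathsf q)$ with $\mathsf q=e^{-4t}$. Jacobi's product formula [WW, §21.3] states that
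$$\vartheta_1(x,\mathsf q)=2\mathsf q^{1/4}\sin x\prod_{m\ge1}(1-\mathsf q^{2m})(1-2\mathsf q^{2m}\cos2x+\mathsf q^{4m}).$$
For $\xi=\cos x$, the last factor equals $(1+\mathsf q^{2m})^2-4\mathsf q^{2m}\xi^2$. Hence
$$A_t(\xi):=\partial_\xi F_t(\xi)=c_t\prod_{m\ge1}\Big(1-\frac{\xi^2}{\cosh^2(4mt)}\Big),\qquad c_t=\frac4\pi\sum_{j\ \mathrm{odd}}e^{-j^2t}. \tag{3}$$
The value of $c_t$ is found by setting $x=\pi/2$.

A general solution of the heat equation may exceed $\max f_t$, so we need values $|\xi|>1$. Let $J_t=(-\cosh2t,\cosh2t)$.

**Lemma 5.** *$F_t$ is an increasing diffeomorphism from $J_t$ onto an open interval containing $[-1,1]$.*

*Proof.* By (3), $A_t>0$ on $J_t$. The heat kernel $g_t(y)=(4\pi t)^{-1/2}e^{-y^2/4t}$ satisfies $g_t(2it-y)=e^{t+iy}g_t(y)$. Therefore
$$F_t(\cosh2t)=f_t(2it)=e^t\int_{\mathbb R}g_t(y)|\cos y|\,dy>e^t\int_{\mathbb R}g_t(y)\cos y\,dy=1.$$
Since $F_t$ is odd, the lemma follows. ∎

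### 2.2. Comparing two times

Fix $T>0$. For $0<t\le T$ put $s=2T-t$, so that $s\ge t$. On $J_t$ we have three coordinates:
$$\xi,\qquad w=F_t(\xi),\qquad v=F_s(\xi).$$
Define
$$\beta=\frac{A_t}{A_s}=\frac{dw}{dv},\qquad R=(1-\xi^2)A_s^2,\qquad P=(1-\xi^2)A_t^2=\beta^2R .$$
**A prime on these functions denotes $\partial_v=A_s^{-1}\partial_\xi$ at fixed $t$.** We regard $P$ as a function $P(t,w)$. It satisfies $P(t,f_t)=(\partial_xf_t)^2$, and it is negative where $|\xi|>1$.

**Lemma 6.** *Let $0<t<T$.*

*(i) The functions $\beta$ and $R$ are even in $v$ and strictly decreasing for $v\ge0$. Moreover $0<\beta\le c_t/c_s$.*

*(ii) We have $-(\log\beta)''\ge\chi_t$, where $\chi_t>0$ is continuous in $t$ and $t\chi_t\to1/(2c_{2T}^2)$ as $t\to0$.*

*Proof.* By (3),
$$\log\beta=\log\frac{c_t}{c_s}-\sum_{k\ge1}\frac{a_k}k\xi^{2k},\qquad a_k=\sum_{m\ge1}\big(\cosh^{-2k}(4mt)-\cosh^{-2k}(4ms)\big)>0.$$
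This proves the claims about $\beta$ in (i).

Also by (3), $1/A_s$ is an even power series with nonnegative coefficients, convergent on $J_t$. The same is therefore true of
$$-(\log\beta)''=\frac1{A_s}\,\partial_\xi\Big(\frac2{A_s}\sum_{k\ge1}a_k\xi^{2k-1}\Big).$$
So this function is at least its value at $\xi=0$, which is $\chi_t:=2a_1/c_s^2$. As $t\to0$, Riemann sums give $ta_1\to\int_0^\infty\cosh^{-2}(4y)\,dy=1/4$. This proves (ii).

By (3), $R$ is strictly decreasing for $0\le\xi\le1$. Now let $\xi=\cosh y$ with $0<y<2t$, so that $\sqrt{-R}=\sinh y\,A_s(\cosh y)$. Using $\cosh^2a-\cosh^2y=\sinh(a+y)\sinh(a-y)$, we find
$$\begin{aligned}\partial_y\log\sqrt{-R}&=\coth y+\sum_{m\ge1}\big(\coth(4ms+y)-\coth(4ms-y)\big)\\&=1+\sum_{m\ge0}\big(\coth(4ms+y)-\coth(4ms+4s-y)\big).\end{aligned}$$
Every term of the last sum is positive, because $y<2s$. So $R$ is strictly decreasing in this range too. ∎

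For $0<t\le T$ and $|w|\le1$, define
$$\Phi(t,w)=\frac{w^2}2+\int_t^T(\beta R)(t_1,w)\,dt_1 ,$$
where $\beta R$ is expressed as a function of time and $w$. By Lemma 5, $\Phi$ is well defined and smooth. It is even in $w$. Put
$$\omega=\frac{\beta'^2}\beta-\beta''=-\beta(\log\beta)''.$$

**Lemma 7.** *We have $\Phi_t=-\beta R$, $\Phi_w=v$, and*
$$\Phi_{ww}=\frac1\beta,\qquad\Phi_{tw}=-R'-\frac{\beta'R}\beta,\qquad\Phi_{tt}=\frac12\beta R'^2+\omega R^2 .$$

*Proof.* The formulas for $\Phi_t$ and $\Phi_{tw}$ are immediate, since $\partial_w=\beta^{-1}\partial_v$.

From $\partial_\xi R=2A_s\,\mathcal LF_s$ we get $\mathcal Lv=R'/2$. Hence $\mathcal L=R\,\partial_v^2+\frac12R'\partial_v$, and
$$\ell:=\mathcal Lw=\beta'R+\tfrac12\beta R'.$$
At fixed $\xi$ we have $\partial_tw=\ell$ and $\partial_tv=-R'/2$. Consequently
$$\partial_t|_w=\partial_t|_\xi-\frac\ell\beta\,\partial_v,\qquad\partial_t|_w\,v=-\frac{R'}2-\frac\ell\beta=\Phi_{tw}.$$
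At $t=T$ we have $v=w=\Phi_w$. Thus $\Phi_w=v$ for all $t$, and $\Phi_{ww}=1/\beta$.

Finally, $\beta R=(1-\xi^2)\,\partial_\xi w\,\partial_\xi v$, so
$$\partial_t|_\xi(\beta R)=R\big(\ell'-\tfrac12\beta R''\big)=\beta''R^2+\tfrac32\beta'RR'.$$
Therefore
$$\Phi_{tt}=-\beta''R^2-\tfrac32\beta'RR'+\frac\ell\beta(\beta R'+\beta'R)=\tfrac12\beta R'^2+\omega R^2.\qquad∎$$

## 3. An inequality of Reilly type

For $v\in C^\infty(M)$ set
$$\rho=|\nabla v|^2,\qquad Y=\Delta v\,\nabla v-\nabla^2v\,\nabla v .$$
The field $Y$ vanishes when $v$ depends on only one Euclidean variable. The next lemma controls the term that distinguishes higher dimensions from dimension one.

**Lemma 8.** *Let $|v|\le v_1$. Let $\beta\ge0$ and $R$ be smooth even functions on $[-v_1,v_1]$. Suppose that on $[0,v_1]$ the function $\beta$ is nonincreasing and $R$ is strictly decreasing. Then*
$$\Big\langle\beta(v)\big(\Delta v-\tfrac12R'(v)\big)^2+\beta'(v)\,Y\cdot\nabla v\Big\rangle\ge0. \tag{4}$$

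*Proof.* For $|z|\le v_1$ and $\rho\ge0$ define
$$\Lambda(z,\rho)=\int_{|z|}^{v_1}\big(\rho-R(z)+R(y)\big)_+\,|\beta'(y)|\,dy,\qquad a(z,\rho)=\int_{|z|}^{v_1}\mathbf 1_{\{\rho>R(z)-R(y)\}}\,|\beta'(y)|\,dy .$$
The equation $\rho=R(z)-R(y)$ has at most one solution $y\ge0$. By dominated convergence, $a$ is continuous and $\Lambda$ is $C^1$. Moreover
$$\Lambda_\rho=a,\qquad\Lambda_z=\beta'(z)\rho-aR'(z),\qquad0\le\Lambda\le a\rho,\qquad0\le a\le\beta(z). \tag{5}$$
From now on we evaluate these functions at $(v,|\nabla v|^2)$.

On the open set $\{\rho>0\}$ let $e=\nabla v/|\nabla v|$. Write $\nabla^2v\,e=\alpha e+\eta$ with $\eta\perp e$. Let $H$ be the restriction of the form $\nabla^2v$ to $e^\perp$, and let $\tau=\operatorname{tr}H=\Delta v-\alpha$. Then
$$Y=|\nabla v|(\tau e-\eta),\qquad Y\cdot\nabla v=\rho\tau,\qquad Y\cdot\nabla\rho=2\rho(\alpha\tau-|\eta|^2).$$
Bochner's formula gives
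$$\begin{aligned}\operatorname{div}Y&=(\Delta v)^2-|\nabla^2v|^2-\mathrm{Ric}(\nabla v,\nabla v)\\&=2(\alpha\tau-|\eta|^2)+\tau^2-|H|^2-\mathrm{Ric}(\nabla v,\nabla v).\end{aligned}$$
Let $X=(\Lambda/\rho)Y$. Using (5), we obtain
$$\begin{aligned}\operatorname{div}X&=\Lambda_z\tau+2\Big(a-\frac\Lambda\rho\Big)(\alpha\tau-|\eta|^2)+\frac\Lambda\rho\operatorname{div}Y\\&=\beta'\rho\tau+a(2\alpha-R')\tau-2a|\eta|^2+\frac\Lambda\rho\big(\tau^2-|H|^2-\mathrm{Ric}(\nabla v,\nabla v)\big)\\&\le\beta'\rho\tau+a\big((2\alpha-R')\tau+\tau^2\big)\\&=\beta'\rho\tau+a\big((\Delta v-\tfrac12R')^2-(\alpha-\tfrac12R')^2\big)\\&\le\beta'\,Y\cdot\nabla v+\beta(\Delta v-\tfrac12R')^2 .\end{aligned}$$
The second line also shows that $\operatorname{div}X$ is bounded on $\{\rho>0\}$.

It remains to handle the critical points of $v$. The field $X_\varepsilon=\Lambda Y/(\rho+\varepsilon)$ is $C^1$ on $M$. Its divergence is zero on $\{\rho=0\}$, because both $\Lambda$ and $Y$ vanish there. On $\{\rho>0\}$,
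$$\operatorname{div}X_\varepsilon=\frac\rho{\rho+\varepsilon}\operatorname{div}X+\frac{2\varepsilon\Lambda}{(\rho+\varepsilon)^2}(\alpha\tau-|\eta|^2).$$
By (5), the last term is uniformly bounded, and it tends to zero pointwise as $\varepsilon\to0$. Since $\int_M\operatorname{div}X_\varepsilon=0$, we get $\int_{\{\rho>0\}}\operatorname{div}X=0$. On $\{\rho=0\}$ the integrand in (4) is nonnegative. This proves (4). ∎

## 4. Convexity and the main inequality

For $q>0$ define
$$\kappa(t,q)=-\partial_q\Theta(t,q)=4tq\sum_{j\ \mathrm{odd}}e^{-t(\pi jq/2)^2},$$
and the *deficit*
$$D_u(t,q)=G_u(t)-\Theta(t,q)+\kappa(t,q)\,(p(u)-q).$$
The deficit is unchanged if lengths are multiplied by a factor $a$, time by $a^2$, and $q$ by $1/a$. It therefore suffices to study $q=2/\pi$.

We use two inequalities of Bakry and Ledoux [BL]; see also [BGL, §§8.5–8.6]. Let $\mathcal U$ be the Gaussian isoperimetric function on $[0,1]$, and set $I(w)=2\,\mathcal U(\frac{1+w}2)$. Then $I$ is continuous on $[-1,1]$ with $I(\pm1)=0$. In the interior, $I>0$ and $I\,I_{ww}=-1$. For smooth $g:M\to[-1,1]$, the two inequalities are
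$$\sqrt{2t}\,|\nabla e^{t\Delta}g|\le I(e^{t\Delta}g)\le e^{t\Delta}\sqrt{I(g)^2+2t|\nabla g|^2}.$$
Approximate a configuration $u$ strictly in $BV$ by such functions. Since $I(u)=0$, the function $w=e^{t\Delta}u$ satisfies
$$|\nabla w|^2\le\frac{I(w)^2}{2t},\qquad\langle I(w)\rangle\le\sqrt{2t}\,p(u). \tag{6}$$

**Proposition 9.** *Let $u\in BV(M;\{\pm1\})$, $w=e^{t\Delta}u$ and $T>0$. Then*
$$D_u\big(2T,\tfrac2\pi\big)\ge2\int_0^T(T-t)\,\chi_t\Big(\frac{c_{2T-t}}{c_t}\Big)^3\Big\langle\big(|\nabla w|^2-P(t,w)\big)^2\Big\rangle\,dt. \tag{7}$$
*In particular, $D_u(t,q)\ge0$ for all $t,q>0$.*

*Proof.* Since $|w|\le1$, we may define, for $0<t\le T$,
$$Z(t)=\langle\Phi(t,w)\rangle,\qquad v=\Phi_w(t,w).$$
Let $\rho$ and $Y$ be associated with $v$ as in Section 3. Then
$$\nabla w=\beta\nabla v,\qquad\Delta w=\beta\Delta v+\beta'\rho .$$
Dots will denote time derivatives.

**Step 1: convexity.** By Lemma 7 and integration by parts,
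$$\dot Z=-\langle\beta(\rho+R)\rangle=-\Big\langle\frac{|\nabla w|^2+P}\beta\Big\rangle \tag{8}$$
and
$$\ddot Z=\Big\langle\Phi_{tt}+2\Phi_{tw}\Delta w+\frac{(\Delta w)^2}\beta+\Delta v\,\Delta w\Big\rangle .$$

The first term is $\frac12\beta R'^2+\omega R^2$. The second is
$$2\Phi_{tw}\Delta w=-2\beta R'\Delta v-2\beta'R\,\Delta v-2\beta'R'\rho-2\frac{\beta'^2}\beta R\rho .$$
Since $\langle-\beta'R\,\Delta v\rangle=\langle(\beta''R+\beta'R')\rho\rangle$, its average is
$$\langle2\Phi_{tw}\Delta w\rangle=\langle-2\beta R'\Delta v-2\omega R\rho\rangle .$$

The last two terms add up to $2\beta(\Delta v)^2+3\beta'\rho\Delta v+\beta'^2\rho^2/\beta$. We also have
$$\operatorname{div}(\beta'\rho\nabla v)=\beta''\rho^2+3\beta'\rho\Delta v-2\beta'\,Y\cdot\nabla v .$$
So their average is $\langle2\beta(\Delta v)^2+\omega\rho^2+2\beta'\,Y\cdot\nabla v\rangle$.

Adding the three contributions gives the identity
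$$\ddot Z=\big\langle\omega(\rho-R)^2\big\rangle+2\Big\langle\beta\big(\Delta v-\tfrac12R'\big)^2+\beta'\,Y\cdot\nabla v\Big\rangle . \tag{9}$$
Let $t<T$. By Lemma 6(i), Lemma 8 applies with $v_1=F_s(F_t^{-1}(1))$, so the second average in (9) is nonnegative. Lemma 6 also gives $\omega\ge\chi_t\beta$ and $\beta\le c_t/c_s$. Since $\rho-R=\beta^{-2}(|\nabla w|^2-P)$, we conclude that
$$\ddot Z\ge\chi_t\,(c_s/c_t)^3\,\big\langle(|\nabla w|^2-P)^2\big\rangle . \tag{10}$$

**Step 2: the initial slope.** View $\beta$ as a positive function of $w\in[-1,1]$. Then $\beta\beta_{ww}=(\log\beta)''\le-\chi_t$. The function $\tilde I=\sqrt{\chi_t}\,I$ satisfies $\tilde I\tilde I_{ww}=-\chi_t$ and vanishes at $\pm1$.

If $\tilde I-\beta$ had a positive maximum, it would be attained in the interior. At that point
$$(\tilde I-\beta)_{ww}\ge\chi_t\big(1/\beta-1/\tilde I\big)>0,$$
which is impossible. Hence $\beta\ge\sqrt{\chi_t}\,I(w)$.

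The first inequality of (6), applied to $f_t$ on the circle, gives $P(t,w)\le I(w)^2/(2t)$ where $|\xi|\le1$. The same bound holds where $|\xi|>1$, since $P<0$ there. By (8) and (6),
$$-\dot Z(t)\le\Big\langle\frac{I(w)^2}{t\beta}\Big\rangle\le\frac{\langle I(w)\rangle}{t\sqrt{\chi_t}}\le\sqrt{\frac2{t\chi_t}}\;p(u).$$
Lemma 6(ii) now yields
$$\liminf_{t\to0}\dot Z(t)\ge-2c_{2T}\,p(u). \tag{11}$$

**Step 3: comparison with stripes.** Let $Z_*$ be the function $Z$ for $\operatorname{sgn}\cos x$ on $\mathbb R/2\pi\mathbb Z$. In this case $w=f_t$ and $v=f_s$. By (8) and Parseval's identity,
$$\dot Z_*=-2\langle\partial_xf_t\,\partial_xf_s\rangle=-\frac{16}{\pi^2}\sum_{j\ \mathrm{odd}}e^{-2Tj^2}=-2c_{2T}\cdot\frac2\pi .$$
So $Z_*$ is affine. Put $\psi=Z-Z_*$.

The function $\Phi(t,\cdot)$ is even, and $|\Phi_w|\le F_s(\cosh2t)\le C_T$ for $0<t\le T$. Since $|u|=1$, it follows that
$$|Z(t)-\Phi(t,1)|\le C_T\langle1-|w|\rangle\to0\qquad(t\to0).$$
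The same holds for $Z_*$. Hence $\psi(t)\to0$ as $t\to0$.

At the final time, $\Phi(T,w)=w^2/2$ gives $2\psi(T)=G_u(2T)-\Theta(2T,2/\pi)$. Now let $\varepsilon\to0$ in Taylor's formula
$$\psi(T)=\psi(\varepsilon)+(T-\varepsilon)\dot\psi(\varepsilon)+\int_\varepsilon^T(T-t)\ddot Z(t)\,dt .$$
By (11) and monotone convergence,
$$G_u(2T)-\Theta\big(2T,\tfrac2\pi\big)+4Tc_{2T}\big(p(u)-\tfrac2\pi\big)\ge2\int_0^T(T-t)\ddot Z(t)\,dt .$$
Since $4Tc_{2T}=\kappa(2T,2/\pi)$, the left side is the deficit. Inequality (7) follows from (10). ∎

## 5. Equality and stability

**Lemma 10.** *Let $u:\mathbb R^n\to[-1,1]$ be measurable and $w=e^{t\Delta}u$. Suppose that $|\nabla w|^2=P(t,w)$ on a cylinder $(t_1,t_2)\times B$, where $B$ is a ball. Then $u$ is a stripe pattern of density $2/\pi$.*

*Proof.* Suppose first that $\nabla w\equiv0$ on the cylinder. Then $w$ is constant there by the heat equation, while $P(t,w)=0$ forces $|w|=f_t(0)$. This is impossible, because $f_t(0)$ is a nonconstant analytic function of $t$.

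So $P(t,w)>0$ on a smaller cylinder. There we can write $w=f_t(\theta)$ with the smooth function $\theta=\arccos F_t^{-1}(w)$, and $\partial_xf_t(\theta)\ne0$. The hypothesis becomes $|\nabla\theta|=1$. The heat equations for $w$ and $f_t$ then give $\partial_t\theta=\Delta\theta$. Therefore
$$0=(\Delta-\partial_t)|\nabla\theta|^2=2|\nabla^2\theta|^2 .$$
Thus, for some $t$, we have $w(t,x)=f_t(e\cdot x+\varphi)$ on a ball, with $|e|=1$. By analyticity this holds on all of $\mathbb R^n$. Since $e^{t\Delta}$ is injective on bounded functions, $u=\operatorname{sgn}\cos(e\cdot x+\varphi)$. ∎

**Proposition 11.** *Fix $n$ and $t,q>0$.*

*(i) On a flat torus, $D_u(t,q)=0$ if and only if $u$ is a stripe pattern of density $q$.*

*(ii) Let $u_i$ be configurations on $n$-dimensional flat tori with $D_{u_i}(t,q)\to0$. Then $\langle\delta_{q,r}(u_i,\cdot)\rangle\to0$ for every $r>0$.*

*Proof.* Rescale so that $q=2/\pi$, and write the given time as $2T$. Part (i) follows from (7) and Lemma 10.

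For (ii), define for any measurable $u:\mathbb R^n\to[-1,1]$
$$K_u(x)=\int_{T/3}^{T/2}\Big\langle\big(|\nabla w|^2-P(t,w)\big)^2\Big\rangle_{B_1(x)}dt .$$
By (7) and Fubini's theorem, $\langle K_{u_i}\rangle\to0$.

We claim that for each $\varepsilon>0$ there is $\eta>0$ such that $K_u(x)\le\eta$ implies $\delta_{q,r}(u,x)\le\varepsilon$, for all such $u$ and all $x$. If not, then after translating there are functions $U_k$ with $K_{U_k}(0)\to0$ and $\delta_{q,r}(U_k,0)>\varepsilon$. A subsequence converges weakly-$*$ in $L^\infty$ to some $U$.

The heat flows of $U_k$ and their gradients converge pointwise and boundedly for $t\in[T/3,T/2]$. Hence $K_U(0)=0$, and $U$ is a stripe pattern of density $q$ by Lemma 10. In particular $|U|=1$, so
$$\langle|U_k-U|\rangle_{B_r(0)}=\langle1-U_kU\rangle_{B_r(0)}\to0 .$$
This contradiction proves the claim.

Since $\delta_{q,r}\le2$, the claim gives $\langle\delta_{q,r}(u_i,\cdot)\rangle\le\varepsilon+2\langle K_{u_i}\rangle/\eta$. Part (ii) follows. ∎

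**Proof of Theorem 1.** If $p(u)=0$, then $u$ is constant and both sides of (1) equal $1$. Otherwise take $q=p(u)$ in Propositions 9 and 11(i). ∎

## 6. Proofs of Theorem 2 and Corollary 4

**Proof of Theorem 2.** Apply Propositions 9 and 11(i) on a circle, to stripes of density $p\ne q$. They show that $\Theta(t,\cdot)$ lies strictly above each of its tangents away from the point of contact. Hence $\kappa(t,\cdot)$ is strictly decreasing. Comparing the sum defining $\kappa$ with an integral, and using $\pi^2/4\ge2$, we get
$$\kappa(t,0+)=2\sqrt{t/\pi},\qquad0<\kappa(t,q)\le2\sqrt{\pi t}\,e^{-tq^2}. \tag{12}$$
In particular, for nonconstant $u$,
$$0\le1-G_u(t)\le1-\Theta(t,p(u))<2\sqrt{t/\pi}\;p(u). \tag{13}$$

We have $\sum_k|\hat u_k|^2=1$. Tonelli's theorem, applied separately for $t\le1$ and $t>1$, gives
$$N_W(u)=c+\int\big(G_u(t)-\mathbf 1_{\{t\le1\}}\big)d\nu,\qquad N_W^*(p)=c+\int\big(\Theta(t,p)-\mathbf 1_{\{t\le1\}}\big)d\nu .$$
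The parts with $t\le1$ are finite by (13), and $N_W^*(p)$ is finite for $p>0$. Integrating Theorem 1 against $\nu$ proves (a).

If $\gamma\ge\gamma_c$, then $W(0)<\infty$, and (13) gives $\mathcal E(u)>\mathcal E(\pm1)$ for every nonconstant $u$.

Now let $\gamma<\gamma_c$. By (12), the function
$$-\frac{d}{dq}N_W^*(q)=\int\kappa(t,q)\,d\nu(t)$$
is continuous and decreases strictly from $\gamma_c$ to $0$. It therefore equals $\gamma$ at exactly one $q$, which is the unique minimizer of $\gamma p+N_W^*(p)$. For this $q$,
$$\mathcal E(u)-e_*=\int D_u(t,q)\,d\nu(t). \tag{14}$$
Part (b) follows from Propositions 9 and 11(i).

In (c), identity (14) shows that every subsequence has a further subsequence along which $D_{u_i}(t,q)\to0$ for $\nu$-almost every $t$. Since $\nu\neq0$, Proposition 11(ii) applies. Finally, the cubic torus of side $L$ carries stripes of every density $4m/L$ with $m\in\mathbb N$. So its minimal energy tends to $e_*$ as $L\to\infty$. ∎

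**Proof of Corollary 4.** When $\mathrm{Ric}\ge0$, the isoperimetric profile is concave [BP]; see also [Mi]. Hence $h$ is the infimum of $\mathrm{Per}(A)/|A|$ over sets $A$ of half the total volume. For such a set, $u=2\cdot\mathbf 1_A-1$ has mean zero and $p(u)=\mathrm{Per}(A)/|A|$. Theorem 1 gives
$$e^{-\lambda_1t}\ge G_u(t)\ge\frac8{\pi^2}e^{-t(\pi p(u)/2)^2}.$$
Letting $t\to\infty$ yields $\lambda_1\le(\pi p(u)/2)^2$, and we take the infimum over $A$. A circle of length $L$ has $h=4/L$ and $\lambda_1=4\pi^2/L^2$. ∎

## 7. Surface charges: proof of Theorem 3

**Reduction to Theorem 2.** Let $u$ be a configuration on a flat torus $\mathbb T$. Consider divergence-free fields on $\mathbb T\times(0,l)$ with flux $u$ at the bottom and a free top. The field of least energy is the gradient of a harmonic function that vanishes on the top. By Fourier series, its energy per unit area is $N_{W_l}(u)$, where
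$$W_l(\lambda)=\frac{\tanh(l\sqrt\lambda)}{2\sqrt\lambda}=\frac1l\sum_{j\ \mathrm{odd}}\frac1{\lambda+(\pi j/2l)^2}.$$
This multiplier is admissible, with $d\nu_l=\kappa(t,1/l)\,dt/(4t)$. Since $\kappa(t,\cdot)$ is decreasing, the measures $\nu_l$ increase with $l$.

Write $\mathcal E_l=p+N_{W_l}$. Stripes of density $p$ have energy
$$e_l(p)=p+\frac8{\pi^3p}\sum_{j\ \mathrm{odd}}\frac{\tanh(\pi jlp/2)}{j^3}.$$
As $l\to\infty$, this converges to $p+q_*^2/p$ exponentially fast in $C^2_{\rm loc}(0,\infty)$. For large $l$, the function $e_l$ therefore has a critical point $q_l=q_*+O(e^{-cl})$, depending continuously on $l$, and $e_l(q_l)=2q_*+O(e^{-cl})$. By (14) with $\gamma=1$, on every flat torus
$$\mathcal E_l(u)-e_l(q_l)=\int D_u(t,q_l)\,d\nu_l(t)\ge0. \tag{15}$$

**Reflections.** We turn an admissible pair $(u,b)$ on $Q_l$ into a $2l$-periodic pair of height $l$ by reflecting across the lateral faces.

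- If $b$ has zero lateral flux, reflect $u$ and the tangential components of $b$ evenly, and the normal component oddly. The energy per area is unchanged.
- In general, use the opposite parities. The constraint on $b$ is preserved, because the antisymmetrization of a periodic test function vanishes on the lateral faces. The new interfaces add at most $2n/l$ to the energy per area.

**Proof of (a).** The reflections and (15) give
$$\sigma^{\rm per}(Q_L)\ge e_L(q_L),\qquad\sigma^0(Q_L)\ge e_L(q_L),\qquad\sigma(Q_L)\ge e_L(q_L)-2n/L .$$
For the upper bounds, choose an integer $m$ such that $p=4m/L=q_*+O(1/L)$. Take $u=\operatorname{sgn}\cos(2\pi m(x_1+L/2)/L)$, with its harmonic gradient field of zero flux at the top. This pair is periodic and has zero lateral flux, so it is admissible for all three problems. Its energy per area is $e_L(p)$ with $\coth$ in place of $\tanh$, which equals
$$p+q_*^2/p+O(e^{-cL})=2q_*+O(L^{-2}).$$

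**Proof of (b).** The function $L\mapsto Lq_L=Lq_*+o(1)$ is continuous for large $L$. So for large $m$ there is $L_m=4m/q_*+o(1)$ with $L_mq_{L_m}=4m$. Stripes of density $q_{L_m}$ fit the cubic torus of side $L_m$. By (15) and Proposition 11(i), they are its only minimizers.

**Proof of (c).** Suppose the claim fails along periodic minimizers $(u_i,b_i)$ with $L_i\ge l_i\to\infty$. By translation we may assume that the cubes are $\underline Q_{l_i}$. Restrict each pair to $Q_{l_i}$ and apply the second reflection. By (2) and part (a), the resulting $2l_i$-periodic configurations $\tilde u_i$ satisfy
$$\mathcal E_{l_i}(\tilde u_i)\le2q_*+o(1).$$
In particular, $p(\tilde u_i)$ is bounded.

Since $\nu_{l_i}\ge\nu_1$, identity (15) gives $\int D_{\tilde u_i}(t,q_{l_i})\,d\nu_1\to0$. Along a subsequence, $D_{\tilde u_i}(t,q_{l_i})\to0$ for some fixed $t$. Because $q_{l_i}\to q_*$ and $p(\tilde u_i)$ is bounded, also $D_{\tilde u_i}(t,q_*)\to0$. Proposition 11(ii) yields $\langle\delta_{q_*,r}(\tilde u_i,\cdot)\rangle\to0$.

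The cube $\underline Q_{l_i}$ fills the fraction $2^{-n}$ of this torus. Inside the cube, $\delta_{q_*,r}(\tilde u_i,\cdot)=\delta_{q_*,r}(u_i,\cdot)$ except on a boundary layer of width $r$. Hence $\langle\delta_{q_*,r}(u_i,\cdot)\rangle_{\underline Q_{l_i}}\to0$, a contradiction. ∎
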